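\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
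\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[On the degrees of generators of canonical rings]{On the degrees of generators of canonical rings of orbifolds and log canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}


\thanks{{\it Key words}: Canonical rings, orbifolds, $\QQ$-divisors, effective base point freeness, automorphic forms.}

\begin{abstract}
Let $\mathcal{X}$ be a compact complex orbifold of dimension $n$ with ample canonical bundle, and let $e$ be the largest order of the determinant of an element of a stabilizer. For $n=1$, a theorem of Voight and Zureick-Brown says that the canonical ring of $\mathcal{X}$ is generated in degree at most $3e$. For $n\geq 2$, effective base point freeness gives only a bound that is exponential in $e$. We prove that, in every dimension, the canonical ring has generators and relations of degree at most $C_ne$, for an explicit constant $C_n$. A generator of degree at least $e$ is always needed, so the dependence on $e$ is optimal. The result holds more generally for a class of ample $\mathbb{Q}$-divisors on log canonical pairs, with $e$ the largest local Cartier index. We apply it to varieties of general type, to Fano and Calabi--Yau varieties, and to rings of automorphic forms.
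\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal complex projective variety of dimension $n\geq 1$ and let $L$ be an ample $\QQ$-divisor on $X$. The section ring of $L$ is the graded algebra
$$R(X,L)=\bigoplus_{m\geq 0}H^0\big(X,\cO_X(\lfloor mL\rfloor)\big)\,.$$
Every normal, finitely generated, positively graded domain over $\CC$ of dimension at least two arises in this way, after rescaling the grading \cite{Dem88}. Among these rings are the canonical rings of varieties of general type \cite{BCHM10} and the rings of automorphic forms. The search for their generators and relations goes back to the theorems of Max Noether and Petri on canonical curves. To write down a presentation, one needs to know beforehand in which degree the search can stop.

For curves this is well understood. After earlier work of Wagreich \cite{Wag80}, Voight and Zureick-Brown proved in \cite{VZB22} that the canonical ring of a hyperbolic log stacky curve is generated in degree at most $3e$, with relations in degree at most $6e$, where $e$ is the largest order of a stabilizer. Landesman, Ruhm and Zhang treated square roots of the canonical divisor and asked about roots of higher order \cite[Question~8.2]{LRZ16}. Other $\QQ$-divisors on curves of genus zero and one are studied in \cite{OD15,CFO23}. In higher dimension there are bounds for projective spaces and Hirzebruch surfaces \cite{LRZ18}, but to our knowledge it has remained open whether the theorem of Voight and Zureick-Brown has an analogue in any dimension $n\geq 2$.

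The difficulty comes from the difference between two indices. Let $e$ be the largest of the local Cartier indices of $L$, and let $I$ be their least common multiple, so that $IL$ is Cartier. The effective base point free theorems \cite{Kol93,AS95,Fuj09} concern Cartier divisors, and they lead to bounds in terms of $I$. The number $I$ can be exponential in $e$, and no multiple $mL$ with $0<m<I$ is a free Cartier divisor. A bound in terms of $e$ must therefore use sections of different degrees at different points.

We settle this problem in Theorem~\ref{main}. Suppose that there are a $\QQ$-divisor $\Delta$ and an integer $t\geq 0$ such that
\begin{enumerate}[$(i)$]
\item the pair $(X,\Delta)$ is log canonical,
\item $\Delta$ has coefficient at least $1-1/q$ along each prime divisor where $L$ has denominator $q$, and
\item $tL-(K_X+\Delta)$ is nef.
\end{enumerate}
Then $R(X,L)$ is generated in degree at most $12\,(n+7)!\cdot\max(t,e)$, with relations in degree at most $12\,(n+8)!\cdot\max(t,e)$. The three conditions hold with $t=1$ for the canonical divisor of a canonically polarized log orbifold. The dependence on $e$ and on $t$ is optimal, and condition $(ii)$ cannot be removed (see Lemma~\ref{lower} and Example~\ref{necessary}). We make no claim that the constants are optimal. For curves, those of \cite{VZB22} are much smaller, and they also cover tame curves in positive characteristic.

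The proof cuts down the base locus one dimension at a time, following Koll\'ar \cite{Kol93} and Fujino \cite{Fuj09}. For Cartier divisors, new sections are found by an idea that goes back to Shokurov \cite{Sho85}: a non-zero Hilbert polynomial has at most $n$ zeros. Here the Hilbert function is only a quasi-polynomial, and counting its zeros gives a bound of order $e^2$. Our main new ingredient is Theorem~\ref{non-vanishing}. It says that, once the higher cohomology of a graded sheaf vanishes, a section appears within $c_n\,e\,(\sigma/e)^{1/(n+4)}$ further degrees, where $\sigma$ is the least integer such that the sections of positive degree at most $\sigma$ have no common zero. We obtain it from the maximum principle applied to the Hilbert series, whose growth we control with Koszul complexes of inhomogeneous elements. Although $\sigma$ is the very number that we want to bound, it appears with exponent less than one, and this is enough.

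In Corollary~\ref{stacks} we deduce the linear bound for canonical rings of log orbifolds, and for roots of any order of the canonical bundle. For the canonical bundle itself only the determinants of the elements of the stabilizers matter. In Corollary~\ref{pairs} we treat canonical, anticanonical and Calabi--Yau polarizations of singular varieties.

\subsection*{Outline of the article}
Section~\ref{sec:indices} introduces the invariants of a section ring that we compare and gives the examples showing that our hypotheses are needed. Section~\ref{sec:non-vanishing} contains the non-vanishing theorem, which requires no assumption on the singularities of the normal variety $X$. Theorem~\ref{main} is proved in Section~\ref{sec:generators}, and the applications are collected in Section~\ref{sec:applications}.

\subsection*{Note on related work}
The recent preprints \cite{Han26} and \cite{Ope26} give, respectively, a linear bound in Fujita's freeness conjecture and a proof of that conjecture. They concern the dependence on the dimension for line bundles, whereas we study the dependence on the local indices, and we do not use them. In invariant theory, Derksen \cite{Der01} replaced a least common multiple by a polynomial when bounding the degrees of generators in terms of $\sigma$. This corresponds to our last step, Lemma~\ref{koszul}. The main work here is the bound on $\sigma$ itself.

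\section{Section rings and local indices}
\label{sec:indices}

In this section we fix notation and record the elementary inequalities between the invariants of a section ring. We work over $\CC$ and follow \cite{KM98} for singularities of pairs. The log discrepancy of a divisor $E$ over a pair $(X,\Delta)$ is denoted by $A_{X,\Delta}(E)$.

Throughout, $X$ is a normal projective variety of dimension $n\geq 1$ and $L$ is an ample $\QQ$-Cartier $\QQ$-divisor on $X$. We put
$$\cR_m=\cO_X(\lfloor mL\rfloor),\qquad \cR=\bigoplus_{m\in\ZZ}\cR_m,\qquad R_m=H^0(X,\cR_m),\qquad R=R(X,L)=\bigoplus_{m\geq 0}R_m\,.$$
A non-zero local section of $\cR_m$ is a rational function $s$ such that the $\QQ$-Cartier divisor $D_s=\dv(s)+mL$ is effective. We say that $s$ \emph{vanishes} at a point $x$ if $x\in\Supp D_s$. If $s$ does not vanish at $x$, then near $x$ the divisor $mL$ is principal and $s$ is a unit of $\cR$. The homogeneous elements of $R$ vanishing at $x$ span a prime ideal $\fp_x$.

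\begin{definition}\label{def:indices} \
\begin{enumerate}[(1)]
\item The \emph{local index} of $L$ at $x\in X$ is the least integer $j\geq 1$ such that $jL$ is an integral Cartier divisor near $x$. We denote by $e=e(L)$ the largest local index and by $I$ the least common multiple of the local indices.
\item For an integer $d\geq 0$, we let $B_d\subseteq X$ be the set of common zeros of $R_1,\ldots,R_d$, so that $B_0=X$. We denote by $\sigma$ the least $d$ with $B_d=\emptyset$, and by $\beta$ the least $d$ such that $R_1,\ldots,R_d$ generate $R$.
\end{enumerate}
\end{definition}

The numbers $\sigma$ and $\beta$ are finite because $L$ is ample.

\begin{lemma}\label{lower}
We have $e\leq\sigma\leq\beta$. Moreover, $L^k\cdot Z\geq\sigma^{-(k+1)}$ for every subvariety $Z\subseteq X$ of dimension $k$.
\end{lemma}

\begin{proof}
If $s\in R_m$ does not vanish at $x$, then the local index at $x$ divides $m$. This gives $e\leq\sigma$. Since $L$ is ample, no ideal $\fp_x$ contains all the generators of $R$, so $\sigma\leq\beta$.

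Let $M$ be a common multiple of $1,\ldots,\sigma$. The sections $s^{M/m}$, with $s\in R_m$ and $1\leq m\leq\sigma$, generate the ample line bundle $\cO_X(ML)$, so they define a finite morphism. Hence there are homogeneous elements $s_0,\ldots,s_k$, of degrees $d_0,\ldots,d_k\leq\sigma$, that are algebraically independent modulo $\fp_\eta$, where $\eta$ is the generic point of $Z$. If $M$ divides $m$, the monomials of degree $m$ in the $s_i$ restrict to linearly independent sections of $\cO_Z(mL)$. As $m\to\infty$, their number is at least $(1+o(1))\,m^k/(k!\,d_0\cdots d_k)$. Thus $L^k\cdot Z\geq 1/(d_0\cdots d_k)$.
\end{proof}

For a prime divisor $P\subset X$, let $q_P$ be the denominator of the coefficient of $L$ along $P$, and put
$$\Delta_L=\sum_P\Big(1-\frac{1}{q_P}\Big)P\,.$$

\begin{definition}\label{def:admissible}
Let $t\geq 0$ be an integer. We say that $L$ is \emph{$t$-admissible} if there is a $\QQ$-divisor $\Delta\geq\Delta_L$ such that $(X,\Delta)$ is log canonical and $tL-(K_X+\Delta)$ is nef.
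\end{definition}

The first of the following examples explains this definition. The other two show what kind of bound can be expected.

\begin{example}\label{orbifolds}
A \emph{log orbifold} $(\cX,\cD)$ is a smooth proper connected Deligne--Mumford stack $\cX$ with trivial generic stabilizer, together with a reduced normal crossing divisor $\cD$, possibly zero. Let $\pi\colon\cX\to X$ be the coarse space. Let $\cL$ be an ample line bundle on $\cX$, meaning that some positive power of $\cL$ is the pullback of an ample line bundle on $X$.

Let $r_P$ be the ramification index of $\pi$ over a prime divisor $P$. The divisor of a non-zero rational section of $\cL$ equals $\pi^*L$ for an ample $\QQ$-divisor $L$ with $q_P\mid r_P$, and $H^0(\cX,\cL^m)=R_m$ for all $m$. By averaging, $\cL^j$ has an invariant local generator at a point if and only if the stabilizer acts trivially on its fibre. Hence the local index of $L$ at a closed point is the order of the character by which the stabilizer acts on the fibre of $\cL$. The image of a character is cyclic, so $e(L)$ is at most the largest order of an element of a stabilizer.

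We have $K_\cX+\cD=\pi^*(K_X+\Delta)$, where $\Delta$ has coefficient $1$ along the image of $\cD$ and $1-1/r_P$ along any other $P$. Thus $\Delta\geq\Delta_L$. The pair $(X,\Delta)$ is log canonical by \cite[Proposition~5.20]{KM98}, applied to local charts. Therefore $L$ is $t$-admissible whenever $\cL^t\cong\omega_\cX(\cD)$.
\end{example}

\begin{example}\label{lcm}
Let $\cX$ be an orbifold curve of genus two with one stacky point of each order $2,3,\ldots,e$, and let $\cL=\omega_\cX$. Then $e(L)=e$, while $I=\operatorname{lcm}(1,\ldots,e)$ grows exponentially with $e$. Products with smooth canonically polarized varieties give the same values in every dimension.
\end{example}

\begin{example}\label{necessary}
Let $X$ be a smooth curve of genus $g\geq 2$ and let $L$ be a general point. Then $e=1$ and $L$ is $t$-admissible for $t=2g-2$. The first section of positive degree not vanishing at that point has degree $g+1$, so $\beta>t/2$.

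Now let $X=\PP^1$ and let $p_1,\ldots,p_k$ be the first $k$ primes. Choose distinct points $P_i$ and integers $a_i$ such that $L=\sum(a_i/p_i)P_i$ has degree $1/(p_1\cdots p_k)$. Then $e=p_k$, and all the conditions of Definition~\ref{def:admissible} other than $\Delta\geq\Delta_L$ hold with $\Delta=0$ and $t=0$. However, Lemma~\ref{lower} gives $\beta\geq\sqrt{p_1\cdots p_k}$, which is exponential in $e$.
\end{example}

\section{Non-vanishing for graded sheaves}
\label{sec:non-vanishing}

By a \emph{graded sheaf} we mean a quasi-coherent graded $\cR$-module $\cM=\bigoplus_{m\in\ZZ}\cM_m$ that is locally finitely generated. The goal of this section is to find a non-zero section of $\cM_m$ soon after the higher cohomology starts to vanish. Admissibility plays no role here.

Locally on $X$, the algebra $\cR$ is finite over a Laurent polynomial ring $\cO_X[w^{\pm1}]$ with $\deg w=I$. Hence $\Spec_X\cR$ is a variety of dimension $n+1$, and graded submodules and quotients of graded sheaves are graded sheaves. Each $\cM_m$ is a coherent $\cO_X$-module, and
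\begin{equation}\label{period}
\cM_{m+kI}\cong\cM_m\otimes\cO_X(kIL)\qquad\text{for all }m,k\in\ZZ\,.
\end{equation}
We first check that the Hilbert function only involves the local indices.

\begin{lemma}\label{quasi-polynomial}
Let $\cM$ be a graded sheaf. There are polynomials $P_\zeta$ of degree at most $n$, indexed by the roots of unity $\zeta$ of order at most $e$, such that
$$\chi(X,\cM_m)=\sum_\zeta P_\zeta(m)\,\zeta^m\qquad\text{for all }m\in\ZZ\,.$$
\end{lemma}

\begin{proof}
Put $h(m)=\chi(X,\cM_m)$ and let $\tau$ be the shift operator on functions $\ZZ\to\CC$. Let $V$ be the space of functions annihilated by some product of operators $\tau^j-1$ with $1\leq j\leq e$. By \eqref{period} we have $(\tau^I-1)^{n+1}h=0$, so it is enough to prove that $h\in V$.

We use noetherian induction on the support of $\cM$ in $X$, the case $\cM=0$ being clear. Let $x$ be a point of the support and let $j$ be the local index at $x$. For a large multiple $d$ of $I$, the sheaves $\cR_d$ and $\cR_{d+j}$ are globally generated, and both are invertible at $x$. So there are $s\in R_d$ and $s'\in R_{d+j}$ not vanishing at $x$. Multiplication by $s$ or $s'$ is bijective on $\cM$ near $x$, so its kernel and cokernel have strictly smaller support. By induction, $(\tau^d-1)h$ and $(\tau^{d+j}-1)h$ belong to $V$. Their difference is $\tau^d(\tau^j-1)h$, and it follows that $h\in V$.
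\end{proof}

From now on we write
$$r=n+2\qquad\text{and}\qquad\kappa=r(r+1)\,.$$
Given a graded sheaf $\cM$ and a bounded real interval $J$, we put
$$W(J)=\sum_{m\in J\cap\ZZ}\ \sum_{i\geq 0}h^i(X,\cM_m)\,.$$
The next lemma compares $W$ on adjacent intervals. It is essential that the constant depends only on $n$. Homogeneous elements of degree at most $\sigma$ without common zeros may have to be very numerous, so we use inhomogeneous ones.

\begin{lemma}\label{windows}
Let $\cM$ be a graded sheaf. For all integers $a$ and $\rho\geq\sigma$ we have
\begin{align*}
W\big((a-\rho,a]\big)&\leq(2^r-1)\,W\big((a,a+2r\rho]\big)\,,\\
W\big((a,a+\rho]\big)&\leq(2^r-1)\,W\big((a-2r\rho,a]\big)\,.
\end{align*}
\end{lemma}

\begin{proof}
Every homogeneous element of positive degree at most $\sigma$ has a power whose degree lies in $[\rho,2\rho]$. Hence the elements of $\bigoplus_{d=\rho}^{2\rho}R_d$, seen as functions on $\Spec_X\cR$, have no common zero. This variety has dimension $r-1$, so $r$ general elements $f_1,\ldots,f_r$ of that vector space have no common zero either. In other words, they generate the unit ideal of $\cR(U)$ for every affine open set $U\subset X$.

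Let $C=\bigoplus_mC_m$ be the alternating \v{C}ech complex of $\cM$ for a finite affine cover of $X$. It is a bounded complex of graded $R$-modules with $H^i(C_m)=H^i(X,\cM_m)$, and each of its terms is a finite direct sum of graded modules over rings $\cR(U)$. The Koszul complex of $f_1,\ldots,f_r$ on each term is therefore exact, and the total complex
$$K=\bigoplus_{p=0}^rC\otimes\textstyle\bigwedge^p\CC^r$$
is acyclic. Here the Koszul differential raises $p$ by one.

For an interval $J$, write $C_J=\bigoplus_{m\in J\cap\ZZ}C_m$. Put $J_p=(a-\rho+p\rho,\,a+2p\rho]$. Multiplication by $f_i$ sends $C_{J_p}$ into $C_{J_{p+1}}$, so
$$K'=\bigoplus_{p=0}^rC_{J_p}\otimes\textstyle\bigwedge^p\CC^r$$
is a subcomplex of $K$. The projection $K'\to C_{J_0}$ factors as the composite of chain maps $K'\to K\to C\to C_{J_0}$. As $K$ is acyclic, it is zero on cohomology. By the long exact sequence, the total cohomology of $C_{J_0}$ embeds into that of the kernel. This kernel has a filtration whose quotients are, up to shift, the complexes $C_{J_p}\otimes\bigwedge^p\CC^r$ with $1\leq p\leq r$. Hence
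$$W(J_0)\leq\sum_{p=1}^r\binom{r}{p}W(J_p)\,.$$
Since $J_p\subseteq(a,a+2r\rho]$ for $1\leq p\leq r$, the first inequality follows.

The graded dual of $C$, whose part of degree $m$ is $\operatorname{Hom}_\CC(C_{-m},\CC)$, is again a bounded complex of graded $R$-modules whose terms are finite direct sums of graded modules over rings $\cR(U)$. The same argument applied to it gives the second inequality.
\end{proof}

\begin{lemma}\label{growth}
Let $\cM$ be a graded sheaf and put $N=W\big((0,2r\sigma]\big)$. For every real number $y\geq 0$ we have
$$W\big([-y,y]\big)\leq\Big(2+\frac{2y}{\sigma}\Big)^{\kappa}N\,.$$
In particular, $N>0$ if $\cM\neq 0$.
\end{lemma}

\begin{proof}
Let $\rho\geq\sigma$ be an integer and let $J=(a,b]$ be an interval with integer ends and length at least $2r\rho$. By Lemma~\ref{windows}, extending $J$ by $\rho$ on both sides multiplies $W(J)$ by at most $2^{r+1}$. The interval
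$$J^{(k)}=\big(-(2^k-1)r\sigma,\ (2^k+1)r\sigma\big]$$
has length $2r\rho$ with $\rho=2^k\sigma$, and $r$ such extensions turn it into $J^{(k+1)}$. Thus $W(J^{(k)})\leq 2^{\kappa k}N$. If $k$ is the least integer with $2^k>1+y/\sigma$, then $[-y,y]\subseteq J^{(k)}$ and $2^k\leq 2+2y/\sigma$. This proves the inequality. If $\cM\neq 0$, then some $\cM_m$ has a non-zero section by \eqref{period}, so $N>0$.
\end{proof}

We can now prove the non-vanishing theorem. The auxiliary factor that vanishes where a circle meets the imaginary axis is the device used in Newman's proof of the prime number theorem \cite{New80}. Since $e$ denotes the largest local index, we always write $\exp$ for the exponential function.

\begin{theorem}\label{non-vanishing}
Let $\cM$ be a non-zero graded sheaf and let $u$ be an integer such that $H^i(X,\cM_m)=0$ for all $i>0$ and $m>u$. Then $H^0(X,\cM_m)\neq 0$ for some $m$ with $u<m\leq u+T_0$, where
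$$T_0=7\kappa^2\,e\,\Big(\frac{\sigma}{e}\Big)^{1/(n+4)}.$$
\end{theorem}

\begin{proof}
After shifting the grading of $\cM$, we may assume $u=0$. Put $h(m)=\chi(X,\cM_m)$, so that $h(m)=h^0(X,\cM_m)\geq 0$ for $m>0$. By Lemma~\ref{growth},
$$N=\sum_{m=1}^{2r\sigma}h(m)>0\,.$$
Let $T+1$ be the least positive integer at which $h$ does not vanish. Then $T<2r\sigma$, and we have to prove that $T+1\leq T_0$. We may assume $T\geq 1$.

For $\re z>0$ put $F(z)=\sum_{m>0}h(m)\exp(-mz)$. For a root of unity $\zeta$, the function $1/(\zeta^{-1}\exp(z)-1)$ equals $\sum_{m>0}\zeta^m\exp(-mz)$ when $\re z>0$, and $-\sum_{m\leq 0}\zeta^m\exp(-mz)$ when $\re z<0$. Differentiating and using Lemma~\ref{quasi-polynomial}, we see that $F$ extends to a meromorphic function on $\CC$, with
$$F(z)=-\sum_{m\leq 0}h(m)\exp(-mz)\qquad\text{for }\re z<0\,.$$
Its poles have order at most $n+1$, and at each of them $\exp(z)$ is a root of unity of order at most $e$. So the only possible pole with $|z|<2\pi/e$ is $z=0$, and
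$$G(z)=z^{n+1}\Big(1+\frac{e^2z^2}{4}\Big)^{2\kappa}\exp(Tz/2)\,F(z)$$
is holomorphic in a neighbourhood of the disc $|z|\leq 2/e$.

Let $|z|=2/e$ with $x=|\re z|>0$, and write $x=2\xi/e$, where $0<\xi\leq 1$. For $j\geq 0$, put $a_j=|h(T+j)|$ if $\re z>0$ and $a_j=|h(-j)|$ if $\re z<0$. Since $h$ vanishes at $1,\ldots,T$, in both cases we have
$$|\exp(Tz/2)\,F(z)|\leq\exp(-T\xi/e)\sum_{j\geq 0}a_j\exp(-jx)\,.$$
By Lemma~\ref{growth} and the inequality $T<2r\sigma$, the partial sums $S(y)=\sum_{j\leq y}a_j$ satisfy $S(y)\leq(4r+2+2y/\sigma)^\kappa N$. As $e\leq\sigma$, we have $2/(\sigma x)\leq 1/\xi$. Therefore
\begin{align*}
\sum_{j\geq 0}a_j\exp(-jx)&=\int_0^\infty S(w/x)\exp(-w)\,dw\\
&\leq N\xi^{-\kappa}\int_0^\infty(4r+2+w)^\kappa\exp(-w)\,dw\ \leq\ N\xi^{-\kappa}\,\kappa!\,\exp(4r+2)\,.
\end{align*}
We also have $\exp(-T\xi/e)\leq\kappa!\,\big(e/(T\xi)\big)^\kappa$ and $|1+e^2z^2/4|=2\xi$. The powers of $\xi$ cancel in the product. Using $\kappa!\leq(\kappa/2)^\kappa$, which holds for $\kappa\geq 6$, we get
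\begin{equation}\label{upper}
|G(z)|\leq N\Big(\frac{2}{e}\Big)^{n+1}\exp(4r+2)\Big(\frac{\kappa^2e}{T}\Big)^{\kappa}.
\end{equation}
By continuity and the maximum principle, \eqref{upper} holds on the whole disc $|z|\leq 2/e$.

The point $z=1/\sigma$ lies in this disc. There all the terms of the series defining $F$ are non-negative, so
$$G(1/\sigma)\geq\sigma^{-(n+1)}F(1/\sigma)\geq\sigma^{-(n+1)}\exp(-2r)\,N\,.$$
Comparing with \eqref{upper} and dividing by $N$, we obtain
$$\Big(\frac{T}{\kappa^2e}\Big)^\kappa\leq\exp(6r+2)\Big(\frac{2\sigma}{e}\Big)^{n+1}.$$
For $n\geq 1$ we have $(6r+2)/\kappa\leq 5/3$, and $(n+1)/\kappa$ is at most $1/6$ and at most $1/(n+4)$. Since $2^{1/6}\exp(5/3)<6$, we conclude that $T\leq 6\kappa^2e\,(\sigma/e)^{1/(n+4)}$. Hence $T+1\leq T_0$.
\end{proof}

\section{Generators and relations of the section ring}
\label{sec:generators}

In this section $L$ is $t$-admissible and $\Delta$ is as in Definition~\ref{def:admissible}. We first bound $\sigma$, and then the degrees of the generators and relations of $R$. The graded sheaves to which we apply Theorem~\ref{non-vanishing} come from the following case of the vanishing theorem of Ambro and Fujino, see \cite{Amb03} and \cite[Theorem~6.3]{Fuj11}.

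\begin{theorem}\label{ambro-fujino}
Let $\mu\colon Y\to X$ be a morphism of projective varieties with $Y$ smooth. Let $\Theta$ be a $\QQ$-divisor on $Y$ with simple normal crossing support and coefficients in $[0,1]$. If $D$ is an integral divisor on $Y$ with $D\sim_\QQ K_Y+\Theta+\mu^*H$ for an ample $\QQ$-Cartier $\QQ$-divisor $H$ on $X$, then $H^i(X,\mu_*\cO_Y(D))=0$ for all $i>0$.
\end{theorem}

Let $M$ be a positive multiple of $I$, let $\fb$ be the base ideal of a non-empty linear subsystem of $|ML|$, and let $\lambda\geq 0$ be rational. Take a projective log resolution $\mu\colon Y\to X$ of $\Delta$, $\Supp L$ and $\fb$. For each prime divisor $E\subset Y$ put
$$l_E=\ord_E(\mu^*L),\qquad b_E=\frac{\ord_E(\fb)}{M},\qquad a_E=A_{X,\Delta}(E)-\lambda b_E\,.$$
Outside a simple normal crossing divisor we have $l_E=b_E=0$ and $a_E=1$. Let $\cS$ be any set of prime divisors $E\subset Y$ with $a_E=0$. We define $\cN^\cS_m$ as the sheaf whose sections over an open set $U\subseteq X$ are $0$ and the rational functions $s$ such that, for every prime divisor $E$ meeting $\mu^{-1}(U)$,
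\begin{equation}\label{ideal}
\ord_E(s)+ml_E+a_E>0\ \text{ if }E\notin\cS,\qquad \ord_E(s)+ml_E\geq 0\ \text{ if }E\in\cS\,.
\end{equation}
These are graded versions of multiplier ideals and of the non-lc ideals of \cite{Fuj11}.

\begin{lemma}\label{vanishing}
The sum $\cN^\cS=\bigoplus_m\cN^\cS_m$ is a graded ideal sheaf of $\cR$, and $H^i(X,\cN^\cS_m)=0$ for all $i>0$ and $m>t+\lambda$. In particular, $H^i(X,\cR_m)=0$ for all $i>0$ and $m>t$.
\end{lemma}

\begin{proof}
Let $s$ satisfy \eqref{ideal} and let $E$ be the strict transform of a prime divisor $P$ meeting $U$. Since $\Delta\geq\Delta_L$, we have $a_E\leq 1/q_P$. The number $\ord_E(s)+ml_E$ lies in $\frac{1}{q_P}\ZZ$ and is greater than $-1/q_P$, so it is non-negative. Hence $\cN^\cS\subseteq\cR$. It is an ideal because the pullback of an effective $\QQ$-Cartier divisor is effective.

We have $\cN^\cS_m=\mu_*\cO_Y(D)$ with $D=\sum n_EE$, where $n_E=\lceil ml_E+a_E\rceil-1$ for $E\notin\cS$ and $n_E=\lfloor ml_E\rfloor$ for $E\in\cS$. The divisor $\Theta=\sum(n_E+1-ml_E-a_E)E$ has simple normal crossing support and coefficients in $[0,1]$. From $K_Y=\mu^*(K_X+\Delta)+\sum(A_{X,\Delta}(E)-1)E$ we get
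$$D=K_Y+\Theta+\lambda\Big(\mu^*L-\sum b_EE\Big)+\mu^*\big((m-\lambda)L-K_X-\Delta\big)\,.$$
The third term is semiample. By Bertini's theorem it is $\QQ$-linearly equivalent to a small multiple of a smooth divisor transverse to $\Supp\Theta$, which we may add to $\Theta$. The divisor $(m-\lambda)L-K_X-\Delta$ is ample for $m>t+\lambda$, so Theorem~\ref{ambro-fujino} applies.

For the last assertion, take $\lambda=0$ and let $\cS$ be the set of all $E$ with $a_E=0$. As $(X,\Delta)$ is log canonical, $1$ is a section of $\cN^\cS_0$, and so $\cN^\cS=\cR$.
\end{proof}

The next lemma is the familiar bound of the log canonical threshold of a maximal ideal by the dimension, applied on a cyclic cover. It is the second place where the condition $\Delta\geq\Delta_L$ is used.

\begin{lemma}\label{valuation}
Let $Z\subset X$ be a subvariety of codimension $c\geq 1$ with generic point $\eta$. There is a prime divisor $E$ over $X$ with centre $Z$ such that
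$$A_{X,\Delta}(E)\leq c\cdot\ord_E(D_s)$$
for every non-zero homogeneous element $s\in R$ vanishing at $\eta$.
\end{lemma}

\begin{proof}
Write $jL=\dv(\varphi)$ on a neighbourhood $U$ of $\eta$, with $j\geq1$, and let $\pi\colon U'\to U$ be the normalization of $U$ in the field $\CC(X)(\varphi^{1/j})$. Then $\pi^*L$ is principal, and the ramification index of $\pi$ over a prime divisor $P$ is $q_P$. Hence $K_{U'}+\Delta'=\pi^*(K_X+\Delta)$ with $\Delta'=\pi^*(\Delta-\Delta_L)\geq 0$. Let $\eta'$ be a point over $\eta$, with local ring $(\cO,\fm)$.

Choose $y_1,\ldots,y_c\in\fm$ generating a reduction of $\fm$, and $y_{c+1},\ldots,y_n\in\cO$ lifting a transcendence basis of $\cO/\fm$ over $\CC$. Let $E'$ be a prime divisor over $\eta'$ on the normalized blow-up of $(y_1,\ldots,y_c)$ in $\Spec\cO$. It has dimension $c-1$ over $\cO/\fm$ and is finite over $\PP^{c-1}_{\cO/\fm}$, so it dominates this space. Thus $\ord_{E'}(y_1)=\ord_{E'}(\fm)$, and the functions $y_2/y_1,\ldots,y_c/y_1,y_{c+1},\ldots,y_n$ restrict to a transcendence basis of $\CC(E')$. It follows that the form
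$$dy_1\wedge\cdots\wedge dy_n=y_1^{c-1}\,dy_1\wedge d(y_2/y_1)\wedge\cdots\wedge d(y_c/y_1)\wedge dy_{c+1}\wedge\cdots\wedge dy_n$$
has order exactly $c\cdot\ord_{E'}(\fm)-1$ along $E'$. We take its divisor as $K_{U'}$, which is then effective near $\eta'$. This gives
$$A_{U',\Delta'}(E')=c\cdot\ord_{E'}(\fm)-\ord_{E'}(K_{U'}+\Delta')\leq c\cdot\ord_{E'}(\fm)\,.$$

If $s$ vanishes at $\eta$, then $\pi^*D_s$ is an effective principal divisor through $\eta'$, so $\ord_{E'}(\fm)\leq\ord_{E'}(\pi^*D_s)$. Finally, $\ord_{E'}$ restricts on $\CC(X)$ to $k\cdot\ord_E$ for a prime divisor $E$ over $X$ with centre $Z$ and an integer $k\geq 1$, and $A_{U',\Delta'}(E')=k\cdot A_{X,\Delta}(E)$, see the proof of \cite[Proposition~5.20]{KM98}. Dividing by $k$ proves the lemma.
\end{proof}

We now combine these two lemmas with Theorem~\ref{non-vanishing} to remove a component of the base locus. The number $T_0$ is the one in that theorem.

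\begin{lemma}\label{step}
Let $d\geq 0$ be an integer and let $Z$ be an irreducible component of $B_d$ of codimension $c$. Then there are an integer $m$ with $0<m\leq t+cd+T_0$ and a section $s\in R_m$ not vanishing at the generic point $\eta$ of $Z$.
\end{lemma}

\begin{proof}
If $c=0$, we apply Theorem~\ref{non-vanishing} with $\cM=\cR$ and $u=t$, as Lemma~\ref{vanishing} allows. Assume $c\geq 1$. Let $M$ be a common multiple of $I$ and $1,\ldots,d$. Let $\fb$ be the base ideal of the subsystem of $|ML|$ spanned by the sections $s^{M/m}$, with $s\in R_m$ and $1\leq m\leq d$. Its zero set is $B_d$. With $\mu\colon Y\to X$ as above, we put
$$\lambda=\min\Big\{\frac{A_{X,\Delta}(E)}{b_E}\ \Big|\ E\subset Y,\ b_E>0,\ \eta\in\mu(E)\Big\}\,,$$
and we let $S$ be a divisor attaining the minimum. Since $Z\subseteq\mu(S)\subseteq B_d$, we have $\mu(S)=Z$.

The number $\lambda/M$ is the log canonical threshold of $\fb$ at $\eta$ with respect to $(X,\Delta)$. Hence $\lambda\ord_E(\fb)/M\leq A_{X,\Delta}(E)$ for every prime divisor $E$ over $X$ with centre $Z$. For the divisor given by Lemma~\ref{valuation}, the positive number $\ord_E(\fb)/M$ equals $\ord_E(D_s)/m$ for some $s\in R_m$ with $1\leq m\leq d$. We conclude that $\lambda\leq cd$.

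Let $\cS$ be the set of all $E\subset Y$ with $a_E=0$. It contains $S$, and we put
$$\cS'=\cS\setminus\{S\}\qquad\text{and}\qquad\cM=\cN^\cS/\cN^{\cS'}.$$
Every $E\subset Y$ with $\eta\in\mu(E)$ satisfies $a_E\geq 0$. So $1$ belongs to the stalk at $\eta$ of $\cN^\cS_0$, but not to that of $\cN^{\cS'}_0$. Thus $\cM\neq 0$. By Lemma~\ref{vanishing}, for $m>t+cd$ the sheaf $\cM_m$ has no higher cohomology and its global sections lift to $\cN^\cS_m$.

Theorem~\ref{non-vanishing}, with $u=t+cd$, now provides an integer $m$ with $u<m\leq u+T_0$ and a section $s\in H^0(X,\cN^\cS_m)\subseteq R_m$ that does not belong to $H^0(X,\cN^{\cS'}_m)$. By \eqref{ideal} this means $\ord_S(s)+ml_S=0$, that is, $S$ is not a component of $\mu^*D_s$. As $D_s$ is effective and $\QQ$-Cartier, $Z=\mu(S)$ is not contained in $\Supp D_s$.
\end{proof}

\begin{proposition}\label{free}
If $L$ is $t$-admissible, then $\sigma\leq\max\big(6\,n!\,t,\ 12\,(n+6)!\,e\big)$.
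\end{proposition}

\begin{proof}
Put $b=t+\lfloor T_0\rfloor$, $d_0=0$ and $d_{c+1}=cd_c+b$. We claim that $B_{d_c}$ has codimension at least $c$. This is clear for $c=0$. If it holds for $c$, then a component of codimension $c$ of $B_{d_{c+1}}\subseteq B_{d_c}$ would be a component of $B_{d_c}$, and Lemma~\ref{step} excludes this. In particular, $B_{d_{n+1}}$ is empty, so
$$\sigma\leq d_{n+1}=b\cdot n!\sum_{j=0}^n\frac{1}{j!}\leq 3\,n!\,(t+T_0)\,.$$

If $T_0\leq t$, this gives $\sigma\leq 6\,n!\,t$. Otherwise, since $n!\,\kappa^2\leq\frac65(n+4)!$, we get
$$\frac{\sigma}{e}\leq 42\,n!\,\kappa^2\Big(\frac{\sigma}{e}\Big)^{1/(n+4)}\leq 51\,(n+4)!\,\Big(\frac{\sigma}{e}\Big)^{1/(n+4)},$$
and so $\sigma/e\leq\big(51\,(n+4)!\big)^{1+1/(n+3)}$. We have $51^{1/(n+3)}<2.7$, and the inequality of arithmetic and geometric means gives $\big((n+4)!\big)^{1/(n+3)}\leq(n+6)/2$. Hence $\sigma/e\leq 69\,(n+6)\,(n+4)!\leq 12\,(n+6)!$.
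\end{proof}

The passage from $\sigma$ to generators and relations is the standard Koszul argument of \cite{Mum70,Gre84}. We include it because our elements have different degrees.

\begin{lemma}\label{koszul}
Let $x_1,\ldots,x_k\in R$ be homogeneous elements of positive degrees at most $\delta$, with no common zero on $X$. Then the Koszul homology $H_i(x_1,\ldots,x_k;R)$ vanishes in all degrees $m>t+(n+1+i)\delta$.
\end{lemma}

\begin{proof}
The Koszul complex of $x_1,\ldots,x_k$ on $\cR$ is exact, since near each point some $x_j$ is a unit. Let $\mathcal{K}_\bullet$ be its part of degree $m$ and let $\mathcal{Z}_p\subseteq\mathcal{K}_p$ be the sheaf of cycles. The sheaf $\mathcal{K}_p$ is a direct sum of sheaves $\cR_{m'}$ with $m'\geq m-p\delta$. By Lemma~\ref{vanishing}, it has no higher cohomology for $p\leq n+1+i$. The exact sequences $0\to\mathcal{Z}_{p+1}\to\mathcal{K}_{p+1}\to\mathcal{Z}_p\to 0$ then give injections
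$$H_i(x_1,\ldots,x_k;R)_m\hookrightarrow H^1(X,\mathcal{Z}_{i+1})\hookrightarrow\cdots\hookrightarrow H^{n+1}(X,\mathcal{Z}_{i+n+1})\,.$$
The last group is zero because $\dim X=n$.
\end{proof}

We have now all the ingredients for the main theorem.

\begin{theorem}\label{main}
Let $X$ be a normal complex projective variety of dimension $n\geq 1$, and let $L$ be a $t$-admissible ample $\QQ$-divisor on $X$ with largest local index $e$. Then the following hold.
\begin{enumerate}[$(i)$]
\item The largest degree $\beta$ of a minimal homogeneous generator of $R(X,L)$ satisfies
$$e\ \leq\ \beta\ \leq\ 12\,(n+7)!\cdot\max(t,e)\,.$$
\item The ideal of relations among minimal homogeneous generators is generated in degree at most
$$12\,(n+8)!\cdot\max(t,e)\,.$$
\item For every $i\geq 1$, the $i$-th syzygies in the minimal graded free resolution of $R(X,L)$ are generated in degree at most $t+(n+1+i)\beta$.
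\end{enumerate}
\end{theorem}

\begin{proof}
The lower bound in $(i)$ is in Lemma~\ref{lower}. We apply Lemma~\ref{koszul}, with $i=0$ and $\delta=\sigma$, to a homogeneous basis of $R_1\oplus\cdots\oplus R_\sigma$. It shows that every element of degree greater than $t+(n+1)\sigma$ is a sum of products of elements of smaller degree. So $\beta\leq t+(n+1)\sigma$, and $(i)$ follows from Proposition~\ref{free}.

Let now $x_1,\ldots,x_k$ be minimal homogeneous generators of $R$, and let $Q$ be the graded polynomial ring on them. They have no common zero on $X$, and $\Tor_i^Q(R,\CC)=H_i(x_1,\ldots,x_k;R)$. Lemma~\ref{koszul} with $\delta=\beta$ gives $(iii)$. The case $i=1$, together with $(i)$, gives $(ii)$.
\end{proof}

\section{Bounds for canonical rings and rings of automorphic forms}
\label{sec:applications}

We begin with the extension of the theorem of Voight and Zureick-Brown to all dimensions, which is the case $t=1$ of the next corollary. For arbitrary $t$, it provides over $\CC$, and in every dimension, a bound of the kind requested for curves in \cite[Question~8.2]{LRZ16}.

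\begin{corollary}\label{stacks}
Let $(\cX,\cD)$ be a log orbifold of dimension $n\geq1$ with $\omega_\cX(\cD)$ ample, and let $\cL$ be a line bundle with $\cL^t\cong\omega_\cX(\cD)$ for some $t\geq 1$. Let $e$ be the largest order of a root of unity by which an element of a stabilizer acts on a fibre of $\cL$. Then $\bigoplus_{m\geq 0}H^0(\cX,\cL^m)$ is generated in degree at most $12\,(n+7)!\cdot\max(t,e)$, with relations in degree at most $12\,(n+8)!\cdot\max(t,e)$.
\end{corollary}

\begin{proof}
By Example~\ref{orbifolds}, this ring is the section ring of a $t$-admissible divisor with largest local index $e$. So Theorem~\ref{main} applies.
\end{proof}

For singular varieties we obtain the following statement. A divisor has \emph{standard coefficients} if each of its coefficients is $1$ or $1-1/q$ for some integer $q\geq 1$.

\begin{corollary}\label{pairs}
Let $(X,\Delta)$ be a projective log canonical pair of dimension $n\geq1$ with standard coefficients, and let $L$ be an ample $\QQ$-Cartier $\QQ$-divisor with largest local index $e$. Assume that
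\begin{enumerate}[$(i)$]
\item $L=K_X+\Delta$, or
\item $L=-(K_X+\Delta)$, or
\item $L$ is an integral Weil divisor and $-(K_X+\Delta)$ is nef, for instance numerically trivial.
\end{enumerate}
Then $e\leq\beta\leq 12\,(n+7)!\,e$. Moreover, every subvariety $Z\subseteq X$ of dimension $k$ satisfies
$$L^k\cdot Z\geq\big(12\,(n+6)!\,e\big)^{-(k+1)}.$$
\end{corollary}

\begin{proof}
In cases $(i)$ and $(ii)$ the divisor $\Delta_L$ is the fractional part of $\Delta$, and in case $(iii)$ it is zero. So $L$ is $1$-admissible in the first case and $0$-admissible in the other two. The corollary follows from Theorem~\ref{main}, Proposition~\ref{free} and Lemma~\ref{lower}.
\end{proof}

\begin{example}
Let $V$ be a smooth projective variety of general type of dimension $n$. By \cite{BCHM10}, its canonical ring is $R(X,K_X)$, where the canonical model $X$ has canonical singularities and $K_X$ is ample. Corollary~\ref{pairs} shows that the largest degree of a minimal generator of this ring equals the largest index of a point of $X$, up to a factor bounded in terms of $n$. The number of singular points and the least common multiple of their indices play no role.
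\end{example}

\begin{example}
Let $\Omega\subset\CC^n$ be a bounded symmetric domain and let $\Gamma$ be a discrete cocompact group of biholomorphisms of $\Omega$. An automorphic form of weight $m$ is a holomorphic function $f$ on $\Omega$ with $f(\gamma z)\det(d\gamma_z)^m=f(z)$ for all $\gamma\in\Gamma$. By Selberg's lemma, $\Gamma$ has a torsion-free normal subgroup $\Gamma'$ of finite index, and $\Gamma'\backslash\Omega$ is a projective manifold with ample canonical bundle. The ring of automorphic forms is the canonical ring of the quotient stack of this manifold by $\Gamma/\Gamma'$.

Let $e$ be the largest order of $\det(d\gamma_z)$, taken over all $\gamma\in\Gamma$ and $z\in\Omega$ with $\gamma z=z$. By Corollary~\ref{stacks}, the ring of automorphic forms is generated in weight at most $12\,(n+7)!\,e$, with relations in weight at most $12\,(n+8)!\,e$. By Lemma~\ref{lower}, it is never generated in weight less than $e$.
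\end{example}

\begin{thebibliography}{BCHM10}

\bibitem[Amb03]{Amb03}
F.~Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003), 214--233.

\bibitem[AS95]{AS95}
U.~Angehrn and Y.-T.~Siu, \emph{Effective freeness and point separation for adjoint bundles}, Invent. Math. \textbf{122} (1995), 291--308.

\bibitem[BCHM10]{BCHM10}
C.~Birkar, P.~Cascini, C.~D.~Hacon and J.~McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem[CFO23]{CFO23}
M.~Cerchia, J.~Franklin and E.~O'Dorney, \emph{Section rings of $\QQ$-divisors on genus $1$ curves}, arXiv:2312.15128.

\bibitem[Dem88]{Dem88}
M.~Demazure, \emph{Anneaux gradu\'es normaux}, in: Introduction \`a la th\'eorie des singularit\'es II, Travaux en Cours 37, Hermann, 1988, 35--68.

\bibitem[Der01]{Der01}
H.~Derksen, \emph{Polynomial bounds for rings of invariants}, Proc. Amer. Math. Soc. \textbf{129} (2001), 955--963.

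\bibitem[Fuj09]{Fuj09}
O.~Fujino, \emph{Effective base point free theorem for log canonical pairs---Koll\'ar type theorem}, Tohoku Math. J. \textbf{61} (2009), 475--481.

\bibitem[Fuj11]{Fuj11}
O.~Fujino, \emph{Fundamental theorems for the log minimal model program}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 727--789.

\bibitem[Gre84]{Gre84}
M.~Green, \emph{Koszul cohomology and the geometry of projective varieties}, J. Differential Geom. \textbf{19} (1984), 125--171.

\bibitem[Han26]{Han26}
J.~Han, \emph{A linear bound for Fujita's freeness conjecture}, arXiv:2609.01574.

\bibitem[KM98]{KM98}
J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Mathematics 134, Cambridge University Press, 1998.

\bibitem[Kol93]{Kol93}
J.~Koll\'ar, \emph{Effective base point freeness}, Math. Ann. \textbf{296} (1993), 595--605.

\bibitem[LRZ16]{LRZ16}
A.~Landesman, P.~Ruhm and R.~Zhang, \emph{Spin canonical rings of log stacky curves}, Ann. Inst. Fourier \textbf{66} (2016); arXiv:1507.02643.

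\bibitem[LRZ18]{LRZ18}
A.~Landesman, P.~Ruhm and R.~Zhang, \emph{Section rings of $\QQ$-divisors on minimal rational surfaces}, Math. Res. Lett. \textbf{25} (2018); arXiv:1508.05080.

\bibitem[Mum70]{Mum70}
D.~Mumford, \emph{Varieties defined by quadratic equations}, in: Questions on algebraic varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.

\bibitem[New80]{New80}
D.~J.~Newman, \emph{Simple analytic proof of the prime number theorem}, Amer. Math. Monthly \textbf{87} (1980), 693--696.

\bibitem[O'D15]{OD15}
E.~O'Dorney, \emph{Canonical rings of $\QQ$-divisors on $\PP^1$}, Ann. Comb. \textbf{19} (2015); arXiv:1407.4660.

\bibitem[Ope26]{Ope26}
OpenAI, \emph{Fujita's freeness conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[Sho85]{Sho85}
V.~V.~Shokurov, \emph{A nonvanishing theorem}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{49} (1985), 635--651.

\bibitem[VZB22]{VZB22}
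J.~Voight and D.~Zureick-Brown, \emph{The canonical ring of a stacky curve}, Mem. Amer. Math. Soc. \textbf{277} (2022); arXiv:1501.04657.

\bibitem[Wag80]{Wag80}
P.~Wagreich, \emph{Algebras of automorphic forms with few generators}, Trans. Amer. Math. Soc. \textbf{262} (1980), 367--389.

\end{thebibliography}

\end{document}
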